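\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Krull--Schmidt beyond countable generation]
{Strongly flat modules and the Krull--Schmidt theorem beyond countable generation}
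\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorem of Crawley, J\'onsson and Warfield, the class of direct sums of countably generated modules with local endomorphism rings is closed under direct summands. We prove that Martin's axiom extends this theorem to $\kappa$-generated modules for every $\kappa<2^{\aleph_0}$, and that the case $\kappa=\aleph_1$ is independent of ZFC. For countable direct sums, the exact bound in ZFC is the dominating number~$\dd$. It is attained by copies of $Q/R$, where $R$ is a commutative local domain with field of fractions~$Q$. It follows that ZFC does not decide whether the completions of strongly flat modules over local domains of cardinality $\aleph_1$ are completions of free modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $S$ be a multiplicative subset of a commutative ring $R$. The \emph{$S$-strongly flat} modules are the direct summands of the modules $G$ which occur in exact sequences
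\begin{equation}\tag{SF}
0\la R^{(\beta)}\la G\la R_S^{(\gamma)}\la0;
\end{equation}
see \cite[Lemma~1.2]{BP}. When $R$ is a domain and $R_S=Q$ is its field of fractions, they are called \emph{strongly flat}. Bazzoni and Positselski \cite{BP} determined when all flat modules have this form. One would also like to know what the summands look like. Over a local ring, Kaplansky's theorem on projective modules suggests that passing to summands produces nothing new. For valuation domains this was a problem of Bazzoni and Salce \cite{BS}, solved affirmatively by \v S\v tov\'\i\v cek and Trlifaj~\cite{ST}.

If $R$ is a local domain and not a field, then $K=Q/R$ has a local endomorphism ring, and tensoring with $K$ takes strongly flat modules to direct summands of~$K^{(\beta)}$. This leads to a much older question, left open by Azumaya's uniqueness theorem~\cite{Az}. Call a module \emph{LE} if its endomorphism ring is local, and \emph{LE-decomposable} if it is a direct sum of LE-modules. Is every direct summand of an LE-decomposable module LE-decomposable? Matlis \cite{Mat1} asked this for direct sums of indecomposable injective modules.

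The principal positive result is due to Crawley and J\'onsson \cite{CJ} and Warfield \cite{War}: the answer is affirmative when the LE-modules are countably generated. Further cases are treated in \cite{FW,HS,Yam} and \cite[Chapter~2]{Fac}. The general question is recorded as open in \cite[\S26]{AF}. Positselski and \v S\v tov\'\i\v cek met it again in \cite[Section~11]{PS}, as a question on projective contramodules.

Our aim is to determine how far countable generation can be relaxed. The answer depends on set theory. We show that Martin's axiom $\MA_\kappa$ implies the Crawley--J\'onsson--Warfield theorem for $\kappa$-generated modules, over any ring and for any number of summands (Theorem~\ref{T:MA}). For countable direct sums no additional axiom is needed, as long as $\kappa$ is smaller than the dominating number $\dd$ (Theorem~\ref{T:d}).

The bound $\dd$ is exact, already for the modules which arise from strong flatness. We construct, in ZFC, a commutative local domain $R$ of cardinality $\dd$ such that $K^{(\N)}$ has a direct summand with no indecomposable decomposition (Theorem~\ref{T:example}). The same is true with the injective envelope of the residue field in place of $K$, so Matlis' question has a negative answer over a commutative domain. Over this ring there is a strongly flat module of countable rank which occurs in no sequence~(SF).

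These results are combined in Theorem~\ref{T:main} and Corollary~\ref{C:indep}. Under Martin's axiom, the Crawley--J\'onsson--Warfield theorem holds for $\kappa$-generated modules precisely when $\kappa<2^{\aleph_0}$. For $\kappa=\aleph_1$ it is independent of ZFC. So is the assertion that, over local domains of cardinality at most $\aleph_1$, the completion of every strongly flat module is the completion of a free module.

Several of our tools are borrowed. The reduction modulo radical morphisms is due to Harada and Sai~\cite{HS}. Correcting an approximate isomorphism on finitely many elements at a time is in the spirit of P\v r\'\i hoda's paper~\cite{Pr}, and the use of Martin's axiom follows the pattern of Shelah's work on the Whitehead problem~\cite{Sh}. Our idempotent is that of Schanuel's nonfree projective module over $k[X^2,X^3]$ (see~\cite{Sw}), evaluated at an infinite generic matrix. In the injective case we use an argument of Chase~\cite{Ch}.

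Section~\ref{S:prel} contains known material. The positive results are proved in Sections~\ref{S:MA} and~\ref{S:count}. In Section~\ref{S:graphs} we introduce the ring over which the generic matrix is defined. Section~\ref{S:null} contains the combinatorial argument behind the example, and Section~\ref{S:domain} the construction of the domain. We return to strongly flat modules in Section~\ref{S:SF}.

\section{Preliminaries}\label{S:prel}

We put $\N=\{1,2,\dots\}$, and $\kappa$ always denotes an infinite cardinal. A module is \emph{$\kappa$-generated} if it has a generating set of cardinality at most~$\kappa$. Unless a commutative ring is specified, modules are taken over an arbitrary associative unital ring. For $M=\bigoplus_{i\in I}M_i$ and $J\subseteq I$, we write $M_J=\bigoplus_{i\in J}M_i$ and denote the projection onto $M_J$ by~$p_J$.

The axiom $\MA_\kappa$ says that, in a preordered set with no uncountable family of pairwise incompatible elements, any $\kappa$ dense subsets are met by a filter. \emph{Martin's axiom} is $\MA_\kappa$ for all $\kappa<2^{\aleph_0}$. The \emph{dominating number} $\dd$ is the least cardinality of a cofinal subset of $\N^\N$ in the pointwise order. One has $\aleph_1\le\dd\le2^{\aleph_0}$. We refer to \cite{Je} for these notions.

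\begin{lem}\label{L:classical}
Let $A$ be a direct summand of a direct sum $M=\bigoplus_{i\in I}M_i$ of LE-modules.
\begin{enumerate}
\item If $A\ne0$, then $A$ has a direct summand isomorphic to some $M_i$.
\item For every finite $J\subseteq I$ there is a decomposition $A=C\oplus A'$, where $C$ is a finite direct sum of LE-modules and $A\cap M_J\subseteq C$.
\item If all the $M_i$ are $\kappa$-generated, then $A$ is a direct sum of $\kappa$-generated modules.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is contained in Azumaya's theorem \cite[12.6]{AF}, and (3) is the Kaplansky--Walker theorem \cite[26.1]{AF}. For (2), let $M=A\oplus B$. By the exchange property \cite[26.4]{AF}, we have $M=M_J\oplus A'\oplus B'$ with $A'\subseteq A$ and $B'\subseteq B$. Put $C=A\cap(M_J\oplus B')$. Then $A=C\oplus A'$ and $C\oplus B/B'\cong M_J$, so $C$ is a finite direct sum of LE-modules by \cite[12.7]{AF}.
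\end{proof}

A morphism $h\colon X\to Y$ is \emph{radical} if no composition $L\to X\overset h\to Y\to L$, with $L$ an LE-module, is invertible. The radical morphisms form an ideal in the category of modules. The next lemma is essentially in \cite{HS}.

\begin{lem}\label{L:radical}
\begin{enumerate}
\item Let $C$ be a finite direct sum of LE-modules, $g\colon X\to C$ a morphism, and $h\colon C\to X$ a radical morphism. Then $1-hg$ is an automorphism of $X$.
\item Let $A$ be a $\kappa$-generated direct summand of an LE-decomposable module. Then there are a $\kappa$-generated LE-decomposable module $N$ and morphisms $a\colon A\to N$, $b\colon N\to A$ such that $1-ab$ and $1-ba$ are radical.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The finite matrix of $gh$ has radical entries. Gaussian elimination shows that $1-gh$ is invertible, hence so is $1-hg$.

(2) Let $\pi\colon M=\bigoplus_{i\in I}M_i\to A$ be a retraction, the $M_i$ being LE-modules. As $A$ is $\kappa$-generated, we may assume $|I|\le\kappa$. For an LE-module $L$, let $V_L(X)$ be the quotient of $\Hom(L,X)$ by the radical morphisms. It is a vector space over the residue division ring of $\End(L)$. A morphism $h$ is radical if and only if $V_L(h)=0$ for all~$L$.

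A noninjective morphism with domain $L$ is radical. Given $u\colon L\to M$ and $0\ne x\in L$, there is a finite $J$ such that $(1-p_J)u$ kills $x$. Consequently $V_L(M)=\bigoplus_iV_L(M_i)$, where $V_L(M_i)$ has dimension one if $M_i\cong L$ and vanishes otherwise. The same applies to every LE-decomposable module.

For each isomorphism type $L$, lift a basis of $V_L(A)$ to morphisms $L\to A$. Together these define $b\colon N\to A$, where $N$ is LE-decomposable and every $V_L(b)$ is bijective. There are at most $\kappa$ summands in $N$, each isomorphic to a direct summand of $A$, so $N$ is $\kappa$-generated. Choose $a_i\colon M_i\to N$ with $ba_i-\pi|_{M_i}$ radical, and let $a$ be the restriction to $A$ of the resulting morphism $M\to N$. Then $V_L(ba)=1$ for all $L$, and therefore $V_L(ab)=1$.
\end{proof}

Now let $R$ be a commutative ring and $S$ a multiplicative set of regular elements. Put $K=R_S/R$, and let $\widehat F=\varprojlim_{s\in S}F/sF$ denote the completion of a module $F$. For a domain we take $S=R\setminus\{0\}$. The following facts go back to Matlis~\cite{Mat2}.

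\begin{lem}\label{L:Matlis}
One has $\End_R(K)\cong\widehat R$. Flat modules $F$ and $F'$ satisfy $\widehat F\cong\widehat{F'}$ if and only if $F\otimes_RK\cong F'\otimes_RK$.
\end{lem}

\begin{proof}
The module $K$ is the union of the cyclic modules $s^{-1}R/R$, and the annihilator of $s$ in $F\otimes_RK$ is $s^{-1}F/F\cong F/sF$. Hence $\Hom_R(K,F\otimes_RK)\cong\widehat F$. This gives the first assertion and one implication.

The functors $\Ext_R^i(K,-)$ and $\Tor^R_i(K,-)$ vanish on $R_S$-modules. Thus the sequence $0\to F\to F_S\to F\otimes_RK\to0$ yields $\widehat F\cong\Ext^1_R(K,F)$. The exact sequence
\[
0\la\Hom_R(R_S,F)\la F\la\Ext^1_R(K,F)\la\Ext^1_R(R_S,F)\la0
\]
then yields $F\otimes_RK\cong\widehat F\otimes_RK$, which gives the other implication.
\end{proof}

\section{Direct summands under Martin's axiom}\label{S:MA}

In this section we turn the approximate isomorphism of Lemma~\ref{L:radical}(2) into an isomorphism. It is easy to correct it on finitely many elements. The point is to allow so few corrections that the countable chain condition holds.

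Fix a $\kappa$-generated direct summand $A$ of a direct sum $M=\bigoplus_{i\in I}M_i$ of LE-modules, and a retraction $\pi\colon M\to A$. Let $N=\bigoplus_{i\in I'}N_i$, $a$ and $b$ be given by Lemma~\ref{L:radical}(2). Consider the pairs $w=(\alpha,\beta)$ of morphisms $\alpha\colon A\to N$, $\beta\colon N\to A$ such that $\alpha-a$ and $\beta-b$ are radical. For finite sets $J\subseteq I$ and $J'\subseteq I'$, put
\begin{align*}
\Lambda_J(\alpha,\beta)&=(\alpha,\ (1-\delta)^{-1}\beta),
 &&\text{where }\delta=(1-\beta\alpha)\pi p_J|_A,\\
\Lambda'_{J'}(\alpha,\beta)&=((1-\delta')^{-1}\alpha,\ \beta),
 &&\text{where }\delta'=(1-\alpha\beta)p_{J'}.
\end{align*}
The inverses exist by Lemma~\ref{L:radical}(1). They differ from the identity by radical morphisms, so the new pairs are of the same kind. This is also true of $w_1+w_2-w_3$, for any three such pairs.

Let $\cO_0=\{(a,b)\}$, and let $\cO_{n+1}$ consist of the results of applying one of these three operations to elements of $\cO_n$. Then $\cO_n\subseteq\cO_{n+1}$, and $\cO=\bigcup_n\cO_n$ is closed under the operations.

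We say that a family of morphisms $(h_\xi)_{\xi\in\Xi}$ \emph{converges} to $h$ if, for each element $x$, we have $h_\xi(x)=h(x)$ for all but finitely many~$\xi$. Convergence of pairs is defined componentwise.

\begin{lem}\label{L:delta}
Every family in $\cO$ with an uncountable index set has an uncountable subfamily converging to an element of $\cO$.
\end{lem}

\begin{proof}
Convergence is compatible with sums and compositions. If automorphisms $h_\xi$ converge to an automorphism $h$, then $h_\xi^{-1}$ converges to $h^{-1}$, because $h_\xi(h^{-1}x)=x$ for all but finitely many $\xi$.

We may assume that the family lies in some $\cO_n$, and argue by induction on $n$. The case $n=0$ is trivial. For $n>0$, we may assume that all its members are obtained from $\cO_{n-1}$ by operations of the same type, and that the arguments of these operations converge to elements of $\cO$. This settles the case of the operation $w_1+w_2-w_3$.

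Suppose the members are $\Lambda_{J_\xi}(w_\xi)$, where $w_\xi$ converges to $w\in\cO$. By the $\Delta$-system lemma, we may assume that $J_\xi\cap J_\eta=J$ for all $\xi\ne\eta$ and a fixed set $J$. Then $p_{J_\xi}$ converges to $p_J$. By the first paragraph, $\Lambda_{J_\xi}(w_\xi)$ converges to $\Lambda_J(w)\in\cO$. The operations $\Lambda'$ are treated in the same way.
\end{proof}

Let $\mathbb P$ be the set of triples $(\alpha,\beta,Z)$, where $(\alpha,\beta)\in\cO$ and $Z$ is a finite subset of $A$ on which $\beta\alpha$ is the identity. We say that $(\alpha',\beta',Z')$ \emph{extends} $(\alpha,\beta,Z)$ if $Z'\supseteq Z$ and $\alpha'$ agrees with $\alpha$ on $Z$.

\begin{lem}\label{L:dense}
For $x\in A$ and $y\in N$, the triples with $x\in Z$ and the triples with $y\in\alpha(Z)$ form two dense subsets of $\mathbb P$.
\end{lem}

\begin{proof}
Let $(\alpha,\beta,Z)\in\mathbb P$. Choose a finite $J$ with $Z\cup\{x\}\subseteq M_J$, and put $(\alpha,\beta')=\Lambda_J(\alpha,\beta)$. For $z\in Z\cup\{x\}$ we have $(1-\delta)z=\beta\alpha z$, that is, $\beta'\alpha z=z$. So $(\alpha,\beta',Z\cup\{x\})$ is an extension.

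Next choose a finite $J'$ with $\alpha(Z)\cup\{y\}\subseteq N_{J'}$, and put $(\alpha',\beta)=\Lambda'_{J'}(\alpha,\beta)$. In the same way, $\alpha'\beta$ is the identity on $\alpha(Z)\cup\{y\}$. For $z\in Z$ this gives $\alpha'z=\alpha'\beta\alpha z=\alpha z$. Hence $(\alpha',\beta,Z\cup\{\beta y\})$ belongs to $\mathbb P$, extends the given triple, and satisfies $\alpha'(\beta y)=y$.
\end{proof}

\begin{lem}\label{L:ccc}
Every uncountable subset of $\mathbb P$ contains two distinct elements with a common extension.
\end{lem}

\begin{proof}
Let $(\alpha_\xi,\beta_\xi,Z_\xi)$, $\xi\in\Xi$, be uncountably many elements. By Lemma~\ref{L:delta} we may assume that $(\alpha_\xi,\beta_\xi)$ converges to some $(\alpha,\beta)\in\cO$. For every $\xi$ there is then a finite set $\Xi_\xi\subseteq\Xi$ such that, for $\eta\notin\Xi_\xi$,
\[
\alpha_\eta=\alpha\ \text{ on }Z_\xi,\qquad \beta_\eta=\beta\ \text{ on }\alpha_\xi(Z_\xi).
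\]
Take a countably infinite set $\Xi'\subseteq\Xi$. Choose $\eta$ outside $\Xi'\cup\bigcup_{\xi\in\Xi'}\Xi_\xi$, and then $\xi\in\Xi'\setminus\Xi_\eta$. Put
\[
(\alpha',\beta')=(\alpha_\xi+\alpha_\eta-\alpha,\ \beta_\xi+\beta_\eta-\beta)\in\cO.
\]
As $\eta\notin\Xi_\xi$, we have $\alpha'=\alpha_\xi$ on $Z_\xi$ and $\beta'=\beta_\xi$ on $\alpha_\xi(Z_\xi)$. The same holds with $\xi$ and $\eta$ interchanged. So $(\alpha',\beta',Z_\xi\cup Z_\eta)$ is a common extension.
\end{proof}

\begin{thm}\label{T:MA}
Assume $\MA_\kappa$. Then every $\kappa$-generated direct summand of an LE-decomposable module is LE-decomposable. Consequently, every direct summand of a direct sum of $\kappa$-generated LE-modules is again such a direct sum.
\end{thm}

\begin{proof}
Keep the above notation, and choose generating sets of $A$ and $N$ of cardinality at most $\kappa$. By Lemma~\ref{L:ccc} and $\MA_\kappa$, some filter in $\mathbb P$ meets the dense sets which Lemma~\ref{L:dense} attaches to these generators.

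For each $(\alpha,\beta,Z)$ in the filter, restrict $\alpha$ to the submodule generated by $Z$. The restriction is injective, since $\beta\alpha$ is the identity there. These submodules form a directed family with union $A$, and the restrictions are compatible. They define a monomorphism $A\to N$ whose image contains the generators of $N$. Thus $A\cong N$. The last assertion follows by Lemma~\ref{L:classical}(3).
\end{proof}

\section{Countable direct sums}\label{S:count}

For countable direct sums, a cardinal inequality can replace Martin's axiom. We run Warfield's argument along every function $\N\to\N$ and show that some function works.

\begin{thm}\label{T:d}
Let $A$ be a direct summand of a countable direct sum $M=\bigoplus_{i\in\N}M_i$ of LE-modules. If $A$ is generated by fewer than $\dd$ elements, then $A$ is LE-decomposable.
\end{thm}

\begin{proof}
We choose decompositions $A=C_s\oplus A_s$, indexed by the finite sequences $s$ in $\N$, starting with $C_\varnothing=0$. Given $s$ and $n\in\N$, use Lemma~\ref{L:classical}(2) to write $A_s=C\oplus A_{sn}$, where $C$ is a finite direct sum of LE-modules containing $A_s\cap M_{[1,n]}$. Put $C_{sn}=C_s\oplus C$. For every $g\in\N^\N$, the submodule $C_g=\bigcup_jC_{g|j}$ is LE-decomposable.

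For $x\in A$, choose $m(x,s)\in\N$ such that the component of $x$ in $A_s$ lies in $M_{[1,m(x,s)]}$. If $g(j+1)\ge m(x,g|j)$ for some $j\ge0$, then $x\in C_g$. Define $g_x\in\N^\N$ recursively: $g_x(j+1)$ is the maximum of $m(x,s)$ over the finitely many sequences $s$ of length $j$ with $s\le g_x|j$ pointwise. By induction on $j$, the condition $x\notin C_g$ implies $g\le g_x$.

Let $x$ run over a generating set of cardinality less than $\dd$. There is a function $g$ which is below none of the $g_x$, and then $C_g=A$.
\end{proof}

\section{Rings attached to graphs}\label{S:graphs}

We now begin the construction of the example. In this section we define a local domain $B$ and a generic triangular matrix over it, whose entries are divisible by many polynomials. Fix a finite field $k$.

An \emph{edge} is a pair $e=(i,j)$ of positive integers with $i<j$. Its \emph{source} is $i$ and its \emph{target} is $j$. A \emph{graph} is a set of edges, and its \emph{vertices} are the sources and targets of these edges. A graph is \emph{locally finite} if each integer is the source of only finitely many of its edges. For a finite set $U\subset\N$ and an integer $\gamma$ larger than its elements, we put $(U\to\gamma)=\{(i,\gamma)\mid i\in U\}$.

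To an edge $e$ with target $j$ we attach a variable $x_e$ and variables $t_{e,\sigma}$, $\sigma\in\{0,1\}^j$. For a finite graph $H$, let $P_H$ be the polynomial ring over $k$ in the variables attached to its edges. For $\varphi\in P_H$ and $e\in H$, let $\varphi^e$ be obtained from $\varphi$ by setting to zero all the variables except the $t_{e,\sigma}$.

\begin{defn}
Let $e\in H$ have target $j$. We denote by $\Phi_e(H)$ the finite set of all $\varphi\in P_H$ such that $\varphi^e\ne0$, $\deg\varphi\le j$, and $\varphi$ involves $x_{e'}$ only for edges $e'$ with target less than $j$.

Let $C_H\subseteq\Frac(P_H)$ be the $k$-algebra generated by the elements
\[
t_{e,\sigma}\quad\text{and}\quad x_e/\varphi,\qquad e\in H,\ \ \varphi\in\Phi_e(H).
\]
Let $\n_H$ be the ideal which they generate, and $B_H$ the $\n_H$-adic completion of~$C_H$.
\end{defn}

The ring $C_H$ is Noetherian. It contains $P_H$, since $1\in\Phi_e(H)$.

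\begin{lem}\label{L:BH}
Let $H'\subseteq H$ be finite graphs.
\begin{enumerate}
\item There is a homomorphism $C_H\to C_{H'}$ which kills the generators attached to the edges outside $H'$. For $e\in H'$, it fixes $t_{e,\sigma}$ and takes $x_e/\varphi$ to $x_e/\varphi'$, where $\varphi'$ is obtained from $\varphi$ by setting to zero the variables attached to $H\setminus H'$.
\item The ring $B_H$ is a Noetherian local domain with residue field $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) First put $x_e=0$ for $e\notin H'$. No denominator becomes zero, so this is defined on $C_H$, and it kills the fractions $x_e/\varphi$ with $e\notin H'$. Then put $t_{e,\sigma}=0$ for $e\notin H'$. The denominators of the remaining fractions stay nonzero, since $\varphi^e$ is unchanged for $e\in H'$. Clearly $\varphi'\in\Phi_e(H')$.

(2) Taking $H'=\varnothing$ in (1) shows that $C_H/\n_H=k$. Build $C_H$ from the polynomial ring in the $t$-variables by adjoining the fractions edge by edge, in order of nondecreasing target. We check that at each step the completion at the ideal of the generators remains a domain.

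A step leads from a ring $C$, with maximal ideal $\n$ and completion $C^\wedge$, to $C'=\bigoplus_{d\ge0}\mathfrak a^dx^d$. Here $x=x_e$ is transcendental over $C$, and $\mathfrak a$ is the fractional ideal generated by the $\varphi^{-1}$ with $\varphi\in\Phi_e(H)\subseteq C$. The $n$-th power of the new maximal ideal is $\bigoplus_d\n^{\max(n-d,0)}\mathfrak a^dx^d$. Hence the completion of $C'$ is $\prod_d(\mathfrak a^d\otimes_CC^\wedge)x^d$. As $C^\wedge$ is a domain which contains $C$ and is flat over it, this is a subring of $\Frac(C^\wedge)[[x]]$.
\end{proof}

The homomorphisms in (1) are transitive and induce \emph{restriction} maps $B_H\to B_{H'}$. Put $B=\varprojlim_HB_H$, and write $c(H)$ for the component of $c\in B$ in~$B_H$. We will often use the implication
\begin{equation}\label{E:mono}
H'\subseteq H,\quad c(H')\ne0\quad\Longrightarrow\quad c(H)\ne0.
\end{equation}
It shows that $B$ is a domain. Moreover, $B$ is local, since $c$ is invertible if and only if $c(\varnothing)\ne0$.

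We view $x_e$ as an element of $B$, with $x_e(H)=0$ for $e\notin H$. Let $X$ be the strictly lower triangular $\N\times\N$ matrix with $x_{(i,j)}$ in row $j$ and column $i$. Let $\cX\subset B$ be the set of all entries of $X^2$ and $X^3$. Note that $0\in\cX$.

\begin{defn}
A \emph{substitution} for $H$ is a $k$-algebra endomorphism $\chi$ of $P_H$ which fixes the $t$-variables, takes the $x$-variables into the ideal they generate, and satisfies $\chi(x_e)/\chi(\varphi)\in\n_H$ for all $e\in H$ and $\varphi\in\Phi_e(H)$.

Here $\chi(\varphi)\ne0$, because $\chi(\varphi)^e=\varphi^e$. A substitution extends to $C_H$, and by continuity to $B_H$.

We denote by $T$ the set of all $b\in B$ with the following property: for every finite graph $H$, any two substitutions for $H$ which agree on all $c(H)$, $c\in\cX$, also agree on $b(H)$.
\end{defn}

The set $T$ is a subalgebra of $B$ containing $\cX$. An element of $T$ which is invertible in $B$ is invertible in $T$. If each component $b(H)$ of some $b\in B$ is an $\n_H$-adic limit of components of elements of $T$, then $b\in T$.

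\section{Matrices with null columns}\label{S:null}

The aim of this section is to show that certain matrices over $B$ have no left inverse. For a column $p\in B^\N$ and a finite graph $H$, put $\supp p(H)=\{i\mid p_i(H)\ne0\}$. This set increases with $H$.

\begin{defn}
A column $p\in B^\N$ is \emph{null} if, for every locally finite graph $G$, the union of the sets $\supp p(H)$ over the finite graphs $H\subseteq G$ is finite.
\end{defn}

If $f$ is a matrix with null columns, then each $f(H)$ is a column-finite matrix over $B_H$. Such matrices can therefore be multiplied componentwise in $H$, and the product again has null columns. The matrix $X$ has null columns.

The first lemma says that, for the columns we are interested in, the support can always be pushed further by adding edges.

\begin{lem}\label{L:twin}
Let $p=(1-X)u+X^2v$ with $u,v\in T^\N$. Let $H$ be a finite graph, $\beta\in\supp p(H)$, and $U=\{i\mid(i,\beta)\in H\}$. Let $\beta'<\gamma$ be larger than $\beta$ and than all the vertices of $H$, and put
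\[
H'=H\cup(U\to\beta'),\qquad H''=H'\cup(\{\beta,\beta'\}\to\gamma).
\]
Then $\beta'\in\supp p(H')$ or $\gamma\in\supp p(H'')$.
\end{lem}

\begin{proof}
Assume that $p_{\beta'}(H')=0$. Put $\lambda=\prod_{i\in U}x_{(i,\beta')}$. Let $\chi'$ be the endomorphism of $P_{H'}$ given by
\[
x_{(i,\beta')}\longmapsto\lambda x_{(i,\beta)},\qquad i\in U,
\]
the other variables being fixed. It fixes all the denominators and takes each $x_e$ to a multiple of itself, so it is a substitution. Let $\chi$ be the substitution for $H''$ given by the same rule together with $x_{(\beta,\gamma)},x_{(\beta',\gamma)}\mapsto0$. A check on the generators shows that restriction from $H''$ to $H'$ intertwines $\chi$ and $\chi'$, and that $\chi'$ does not change restrictions to~$H$.

Let $\ell$ be the row vector with entries $\lambda$ at $\beta$ and $-1$ at $\beta'$, and zero elsewhere. The element $w=\ell\,\chi(p(H''))$ restricts on $H'$ to $\lambda\chi'(p_\beta(H'))$. The second factor restricts on $H$ to $p_\beta(H)\ne0$. Since $B_{H'}$ is a domain, we get $w\ne0$.

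Let $\mu$ be the product of $x_{(\beta,\gamma)}$ and of all $\chi(\varphi)$, where $\varphi\in\Phi_e(H'')$ and $e$ has target $\gamma$. Define $\psi$ in the same way as $\chi$, except that
\[
\psi(x_{(\beta,\gamma)})=\mu\lambda,\qquad\psi(x_{(\beta',\gamma)})=-\mu.
\]
These two variables occur in no denominator, so $\psi$ is a substitution for $H''$.

Put $Z=\chi(X(H''))$. Then $\psi(X(H''))=Z+Y$, where row $\gamma$ of $Y$ is $\mu\ell$ and its other rows vanish. Row $\beta'$ of $Z$ is $\lambda$ times row $\beta$, so $\ell Z=0$. Column $\gamma$ vanishes in both $Z$ and $Y$. Hence $YZ=ZY=Y^2=0$, which gives $(Z+Y)^2=Z^2$ and $(Z+Y)^3=Z^3$.

By the definition of $T$, the substitutions $\chi$ and $\psi$ agree on $u(H'')$ and $v(H'')$. Writing $\bar u=\chi(u(H''))$, we obtain $\psi(p(H''))-\chi(p(H''))=-Y\bar u$. Also $\ell\bar u=w$, because $\ell Z=0$. Therefore
\[
\psi(p_\gamma(H''))-\chi(p_\gamma(H''))=-\mu w\ne0,
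\]
and $p_\gamma(H'')\ne0$.
\end{proof}

For a null column this cannot go on forever. At some stage the support reaches any prescribed distant vertex, and no other distant vertex.

\begin{lem}\label{L:terminal}
Let $p=(1-X)u+X^2v$, with $u,v\in T^\N$, be a null column. Suppose that $\supp p(\varnothing)$ contains an integer larger than $n_0$. Then there are $n>n_0$, a finite graph $G$ with vertices in $(n_0,n]$, and a set $U\subseteq(n_0,n]$ such that
\[
\supp p\bigl(G\cup(U\to\alpha)\cup H\bigr)\cap(n,\infty)=\{\alpha\}
\]
for every $\alpha>n$ and every finite graph $H$ with vertices in $(n,\infty)$.
\end{lem}

\begin{proof}
Call a pair $(G,U)$, formed by a finite graph and a finite set, \emph{live} if $\gamma\in\supp p(G\cup(U\to\gamma))$ for all sufficiently large $\gamma$. Lemma~\ref{L:twin} has the following consequence.
\begin{itemize}
\item[$(*)$] If $\beta\in\supp p(H)$ and $U=\{i\mid(i,\beta)\in H\}$, then either $(H,U)$ is live, or $(H\cup(U\to\beta'),\{\beta,\beta'\})$ is live for some $\beta'>\beta$.
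\end{itemize}
Applying $(*)$ to $H=\varnothing$, we find a live pair $(G_1,U_1)$ involving only integers larger than $n_0$.

Suppose the lemma is false. Given a live pair $(G_j,U_j)$ involving only integers larger than $n_0$, choose $n_j>n_{j-1}$ which bounds these integers and such that the condition of liveness holds for all $\gamma>n_j$. The conclusion fails for $(n_j,G_j,U_j)$, for some $\alpha$ and $H$. Put $H^*=G_j\cup(U_j\to\alpha)\cup H$. By liveness and \eqref{E:mono}, $\alpha\in\supp p(H^*)$. So this support contains some $\beta>n_j$ different from~$\alpha$.

All the edges of $H^*$ with target $\beta$ belong to $H$. Thus $(*)$, applied to $H^*$ and $\beta$, provides a live pair $(G_{j+1},U_{j+1})$ with $G_{j+1}\supseteq H^*$ and $U_{j+1}\subset(n_j,\infty)$. The sources of the edges in $G_{j+1}\setminus G_j$ lie in $U_j\cup(n_j,\infty)$, so they exceed~$n_{j-1}$.

It follows that $\bigcup_jG_j$ is locally finite. But $\supp p(G_{j+1})$ contains an integer larger than $n_j$ for every $j$. This contradicts the assumption that $p$ is null.
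\end{proof}

\begin{prop}\label{P:noinverse}
Let $u,v$ be $\N\times\N$ matrices over $T$ with null columns, and let $p=(1-X)u+X^2v$. There is no matrix $f$ over $B$ with null columns such that $fp=1$.
\end{prop}

\begin{proof}
Suppose that $fp=1$. The columns of $p(\varnothing)$ are linearly independent over $k$, so only finitely many of them are supported in a given finite set. Starting with $n_0=0$, we can thus choose recursively $l_j$, $n_j$, $G_j$, $U_j$ for $j\ge1$, such that $l_{j+1}>l_j+1$ and $(n_j,G_j,U_j)$ satisfies Lemma~\ref{L:terminal} for column $l_j$ of $p$ and the bound $n_{j-1}$. The graph
\[
\Gamma=\bigcup_{j\ge1}\Bigl(G_j\cup\bigcup_{n_j<\alpha\le n_{j+1}}(U_j\to\alpha)\Bigr)
\]
is locally finite.

Fix one of the infinitely many $m\in\N$ which differ from all the $l_j$, and consider the following statement.
\begin{itemize}
\item[$(*_j)$] There are $\alpha\le n_j$ and a finite graph $H\subseteq\Gamma$ with vertices in $(n_{j-1},\infty)$ such that $f_{m\alpha}(H)\ne0$.
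\end{itemize}
Row $m$ of $f(\varnothing)$ is nonzero, so $(*_j)$ holds for large $j$ with $H=\varnothing$.

We claim that $(*_{j+1})$ implies $(*_j)$. Let $\alpha$ and $H$ be as in $(*_{j+1})$. If $\alpha\le n_j$, there is nothing to prove. Otherwise put $H^*=G_j\cup(U_j\to\alpha)\cup H\subseteq\Gamma$. By Lemma~\ref{L:terminal}, the $(m,l_j)$-entry of the equation $f(H^*)p(H^*)=1$ reads
\[
\sum_{\beta\le n_j}f_{m\beta}(H^*)\,p_{\beta l_j}(H^*)+f_{m\alpha}(H^*)\,p_{\alpha l_j}(H^*)=0,
\]
and $p_{\alpha l_j}(H^*)\ne0$. We also have $f_{m\alpha}(H^*)\ne0$ by \eqref{E:mono}. Since $B_{H^*}$ is a domain, $f_{m\beta}(H^*)\ne0$ for some $\beta\le n_j$. This proves the claim.

Hence $(*_1)$ holds for infinitely many $m$. This is impossible, because the first $n_1$ columns of $f$ are null.
\end{proof}

\section{A local domain of cardinality $\dd$}\label{S:domain}

In this section we find a subring $R\subseteq T$ such that the matrices $X^2$ and $X^3$ are defined and column-finite modulo every nonzero element of $R$. They will then act on $M^{(\N)}$ for every torsion $R$-module $M$.

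Fix a family $\cG$ of $\dd$ locally finite graphs, closed under deleting finitely many edges, such that every locally finite graph is contained in a member of $\cG$. One can take the cofinite subsets of the graphs $\{(i,j)\mid i<j\le g(i)\}$, where $g$ runs over a cofinal subset of $\N^\N$ of cardinality $\dd$.

For $\zeta\in\{0,1\}^\N$ and an edge $e$ with target $j$, let $\zeta|e$ consist of the first $j$ terms of $\zeta$. For $G\in\cG$, define $y_{\zeta,G}\in T$ by
\[
y_{\zeta,G}(H)=\sum_{e\in H\setminus G}t_{e,\zeta|e}.
\]
Let $\Pi\subseteq T$ be the $k$-algebra generated by $\cX$ and all the $y_{\zeta,G}$. For $a\in\Pi$, the polynomial $a^e=a(H)^e$ does not depend on the graph $H\ni e$. The map $a\mapsto a^e$ is a homomorphism which kills $\cX$, and it takes $y_{\zeta,G}$ to $t_{e,\zeta|e}$ when $e\notin G$.

A property holds for \emph{almost all} edges if the exceptions form a locally finite graph. We call $a\in\Pi$ \emph{large} if $a^e\ne0$ for almost all $e$.

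\begin{lem}\label{L:large}
If $a\in\Pi$ is large, then all but finitely many entries in each column of $X^2$ and of $X^3$ belong to $aT$.
\end{lem}

\begin{proof}
The degrees of the polynomials $a(H)$ are bounded, and together they involve finitely many $x$-variables. Hence there is a locally finite graph $G$ such that $a(H)\in\Phi_e(H)$ whenever $e\in H\setminus G$. For $e\notin G$, put $q_e(H)=x_e/a(H)$ if $e\in H$, and $q_e(H)=0$ otherwise. By Lemma~\ref{L:BH}(1) this defines $q_e\in B$ with $aq_e=x_e$.

The entries in column $i$ of $X^2$ and $X^3$ are sums of monomials given by paths of length $2$ or $3$ starting at $i$. Only finitely many such paths lie in $G$. So all but finitely many of these entries have the form $c=aq$, where $q$ belongs to the ideal of $B$ generated by the $q_e$.

It remains to see that $q\in T$. Let $\chi$ and $\psi$ be substitutions for $H$ which agree on the components of the elements of $\cX$. If $H\subseteq G$, then $q(H)=0$. Otherwise $a(H)\in\Phi_e(H)$ for some $e$, so $\chi(a(H))=\psi(a(H))$ is nonzero. Cancelling it in the equation $\chi(c(H))=\psi(c(H))$ gives $\chi(q(H))=\psi(q(H))$.
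\end{proof}

\begin{lem}\label{L:D}
There is a subalgebra $D\subseteq\Pi$ of cardinality $\dd$ with the following properties.
\begin{enumerate}
\item For all $c\in\cX$, $0\ne a\in D$ and $G\in\cG$, there is $\zeta$ with $c+ay_{\zeta,G}\in D$.
\item Every nonzero element of $D$ is large.
\end{enumerate}
\end{lem}

\begin{proof}
Choose disjoint subsets $Z_0,Z_1,\dots$ of $\{0,1\}^\N$ of cardinality $\dd$. Put $D_0=k$. Given $D_n$, assign distinct sequences $\zeta\in Z_n$ to the triples $(c,a,G)$ with $c\in\cX$, $0\ne a\in D_n$ and $G\in\cG$. Let $D_{n+1}$ be generated over $D_n$ by the corresponding elements $c+ay_{\zeta,G}$. Then $D=\bigcup_nD_n$ has cardinality $\dd$ and satisfies~(1).

We prove (2) by induction on $n$. A nonzero $b\in D_{n+1}$ is a sum $\sum_\nu b_\nu z^\nu$ of distinct monomials in finitely many of the new generators $z_m=c_m+a_my_{\zeta_m,G_m}$, with nonzero coefficients $b_\nu\in D_n$. The elements $b_\nu$ and $a_m$ are large. They are polynomials in elements of $\cX$ and in finitely many $y_{\zeta,G}$ with $\zeta\in Z_0\cup\dots\cup Z_{n-1}$.

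For almost all $e$, the polynomials $b_\nu^e$ and $a_m^e$ are nonzero, $e$ lies in no $G_m$, and the finitely many sequences $\zeta$ under consideration have distinct initial segments $\zeta|e$. For such $e$ we have
\[
b^e=\sum_\nu b_\nu^e\prod_m\bigl(a_m^e\,t_{e,\zeta_m|e}\bigr)^{\nu_m}.
\]
The variables $t_{e,\zeta_m|e}$ are distinct and occur in none of the $b_\nu^e$ and $a_m^e$. Hence $b^e\ne0$.
\end{proof}

For the rest of the section, put $R=\Frac(D)\cap T$, the intersection being taken in $\Frac(B)$.

\begin{prop}\label{P:R}
The ring $R$ is a local domain of cardinality $\dd$ with residue field $k$, and it is not a field. Moreover:
\begin{enumerate}
\item For every $G\in\cG$ there is $0\ne r_G\in R$ such that $r_G(H)=0$ if and only if $H\subseteq G$.
\item Let $0\ne r\in R$. Then $rT\cap R=rR$ and $\cX\subseteq R+rT$. All but finitely many entries in each column of $X^2$ and of $X^3$ belong to $rT$.
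\end{enumerate}
\end{prop}

\begin{proof}
If $r\in R$ and $r(\varnothing)\ne0$, then $r^{-1}$ belongs to both $T$ and $\Frac(D)$. So $R$ is local with residue field $k$. Lemma~\ref{L:D}(1) with $c=0$ and $a=1$ provides an element $r_G=y_{\zeta,G}$ as in (1). It is a nonzero nonunit.

The equality $rT\cap R=rR$ follows from the definition of $R$. The ideal $rR$ contains a nonzero element $a\in D$, namely a numerator of $r$. Applying Lemmas~\ref{L:large} and~\ref{L:D} to $a$ gives the rest of (2).
\end{proof}

Put $\overline R=\bigcap_{0\ne r\in R}(R+rT)$. This is a subring of $T$ containing $\cX$. It acts on every torsion $R$-module $M$: if $rx=0$ and $c\in z+rT$ with $z\in R$, we put $cx=zx$. The action is well defined because $rT\cap R=rR$. By Proposition~\ref{P:R}(2), each element of $M$ is killed by all but finitely many entries in a given column of $X^2$ or $X^3$. So the algebra of matrices $k[X^2,X^3]$ acts on $M^{(\N)}$.

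Let $Q$ be the field of fractions of $R$, let $K=Q/R$, and let $E$ be the injective envelope of $k$. The module $K$ is LE by Lemma~\ref{L:Matlis}, and $E$ is LE because it is indecomposable and injective. Both are torsion; for $E$, note that $R$ has no simple ideal. We write $M[I]$ for the submodule of $M$ annihilated by an ideal~$I$. It is preserved by all endomorphisms of~$M$.

\begin{lem}\label{L:rho}
For $M=K$ and for $M=E$, there is a ring homomorphism $\rho\colon\End_R(M)\to T$ with the following properties.
\begin{enumerate}
\item It takes the action of any $c\in\overline R$ to $c$.
\item For every finite graph $H$ and $n\in\N$, there is a finite subset of $M$ such that $\rho(h)(H)\in\n_H^nB_H$ whenever $h$ vanishes on this subset.
\item If each element of $M$ is killed by all but finitely many of $h_1,h_2,\ldots\in\End_R(M)$, then the column $(\rho(h_m))_m$ is null.
\end{enumerate}
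\end{lem}

\begin{proof}
Let $M=K$. Given $H$, choose $0\ne r\in R$ with $r(H)=0$. An endomorphism $h$ acts on $K[rR]=r^{-1}R/R$ as some $z\in R$, unique modulo $rR$. Put $\rho(h)(H)=z(H)$. Comparing two choices of $r$ with their product shows that this is well defined and compatible with restriction. We get a homomorphism into $T$ satisfying (1). If $h$ kills $r_G^{-1}+R$, where $G\in\cG$, then $\rho(h)(H)=0$ for all $H\subseteq G$. This proves (2) and (3).

Let $M=E$. Denote by $I_{H,n}$ the kernel of $R\to B_H/\n_H^nB_H$. The local ring $R/I_{H,n}$ is finite, and $E[I_{H,n}]$ is the injective envelope of $k$ over it. So $E[I_{H,n}]$ is finite, with endomorphism ring $R/I_{H,n}$. The resulting homomorphisms
\[
\End_R(E)\la R/I_{H,n}\la B_H/\n_H^nB_H
\]
are compatible and define $\rho\colon\End_R(E)\to B$. Each $\rho(h)(H)$ is a limit of components of elements of $R$, so $\rho(h)\in T$. Property (2) is clear. So is (1), since $I_{H,n}$ contains a nonzero $r$ with $r(H)=0$.

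To prove (3), let $G$ be locally finite. Choose $G_0\in\cG$ containing $G$ and infinitely many further edges $e_1,e_2,\dots$, and put $G_n=G_0\setminus\{e_1,\dots,e_n\}\in\cG$. The ideals
\[
I_n=\{r\in R\mid r(H)=0\text{ for all finite }H\subseteq G_n\}
\]
increase with $n$. We claim that, for some $n\ge1$,
\begin{equation}\label{E:Chase}
h_m(E[I_n])\subseteq E[I_{n+1}]\quad\text{for all sufficiently large }m.
\end{equation}

Otherwise we can choose recursively $m_1<m_2<\cdots$ and $x_n\in E[I_n]$ such that $h_{m_n}(x_n)\notin E[I_{n+1}]$ and $h_{m_n}(x_j)=0$ for $j<n$. The rule $r\mapsto\sum_nrx_n$ defines a morphism $\bigcup_nI_n\to E$, each sum being finite. By injectivity, it has the form $r\mapsto rx$ for some $x\in E$. Then $x-(x_1+\dots+x_n)\in E[I_{n+1}]$, and so $h_{m_n}(x)\equiv h_{m_n}(x_n)$ modulo $E[I_{n+1}]$. Thus $h_{m_n}(x)\ne0$ for all $n$, contrary to the hypothesis.

Take $n$ and $m$ as in \eqref{E:Chase}, and put $r=r_{G_{n+1}}\in I_{n+1}$. Then $rh_m$ kills $E[I_n]$. Let $H\subseteq G$ be finite, and put $H'=H\cup\{e_{n+1}\}\subseteq G_n$. We have $I_n\subseteq I_{H',j}$ for all $j$, hence $r(H')\rho(h_m)(H')=0$. Since $e_{n+1}\notin G_{n+1}$, the factor $r(H')$ is nonzero. As $B_{H'}$ is a domain, $\rho(h_m)(H')=0$, and therefore $\rho(h_m)(H)=0$.
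\end{proof}

\begin{thm}\label{T:example}
Let $R$ be the local domain of Proposition~\ref{P:R}, and let $M$ be either $Q/R$ or the injective envelope of the residue field. Then $M^{(\N)}$ has a direct summand $A$ which is not a direct sum of indecomposable modules. Moreover, $A$ is not a direct sum of infinitely many nonzero modules.
\end{thm}

\begin{proof}
The identity $(1-X)(1+X)(1+X^2)+X^4=1$ shows that
\[
\varepsilon=\begin{pmatrix}(1+X)(1+X^2)\\X^2\end{pmatrix}
\begin{pmatrix}1-X&X^2\end{pmatrix}
=\begin{pmatrix}1-X^4&X^2(1+X)(1+X^2)\\X^2-X^3&X^4\end{pmatrix}
\]
is idempotent. Its four blocks lie in $k[X^2,X^3]$, so it acts on $M^{(\N)}\oplus M^{(\N)}\cong M^{(\N)}$. Let $A$ be its image.

A morphism between countable direct sums of copies of $M$ is a matrix over $\End_R(M)$ whose columns satisfy the hypothesis of Lemma~\ref{L:rho}(3). Applying $\rho$ to the entries gives a matrix over $T$ with null columns. This respects composition. Indeed, for two such morphisms $g$ and $h$, the endomorphism $(gh)_{ml}-\sum_{j\le n}g_{mj}h_{jl}$ vanishes on a given finite subset of $M$ once $n$ is large. By Lemma~\ref{L:rho}(2), the matrices $\rho(gh)(H)$ and $\rho(g)(H)\rho(h)(H)$ agree modulo every power of $\n_H$, so they are equal. By Lemma~\ref{L:rho}(1), $\rho$ takes the action of $\varepsilon$ to the matrix~$\varepsilon$.

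Suppose that $M^{(\N)}$ is isomorphic to a direct summand of $A$. Then $a\varepsilon b=1$ for a row $a=(a_1,a_2)$ and a column $b=(b_1,b_2)^{\mathsf t}$ of endomorphisms of $M^{(\N)}$. Applying $\rho$, we get $fp=1$, where
\[
f=\rho(a_1)(1+X)(1+X^2)+\rho(a_2)X^2,\qquad p=(1-X)\rho(b_1)+X^2\rho(b_2).
\]
This contradicts Proposition~\ref{P:noinverse}. By Lemma~\ref{L:classical}(1), every nonzero direct summand of $A$ has a direct summand isomorphic to $M$. Hence $A$ is not a direct sum of infinitely many nonzero modules.

If $A$ were a direct sum of indecomposable modules, we would therefore have $A\cong M^n$ for some integer $n\ge0$. Then $\varepsilon$ would factor through $M^n$, and the matrix $\varepsilon(\varnothing)$ over $k$ would have rank at most $n$. But $X(\varnothing)=0$, so $\varepsilon(\varnothing)$ has infinite rank.
\end{proof}

\section{Strongly flat modules}\label{S:SF}

In this section we apply the preceding results to strongly flat modules and deduce the independence theorem. Recall from \cite{BP} that $R$ is \emph{$S$-h-local} if each element of $S$ lies in only finitely many maximal ideals, and each prime ideal meeting $S$ lies in a unique maximal ideal. Every local ring is $S$-h-local.

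\begin{prop}\label{P:SFpos}
Assume $\MA_\kappa$. Let $S$ be a multiplicative set of at most $\kappa$ regular elements in an $S$-h-local commutative ring $R$. Then the completion of every $S$-strongly flat module is isomorphic to the completion of a direct sum of localizations $R_\m$ at maximal ideals.
\end{prop}

\begin{proof}
By \cite[Proposition~4.3]{BP}, every $S$-torsion module over an $S$-h-local ring is the direct sum of its localizations at the maximal ideals $\m$ meeting $S$. In particular, $K=R_S/R$ is the direct sum of the modules $K_\m$. These are $\kappa$-generated, and they are LE by Lemma~\ref{L:Matlis} applied to $R_\m$.

Let $F$ be a direct summand of a module $G$ as in (SF). Then $F\otimes_RK$ is a direct summand of $G\otimes_RK\cong K^{(\beta)}$. By Theorem~\ref{T:MA} and Lemma~\ref{L:classical}(1), it is a direct sum of modules of the form $K_\m=R_\m\otimes_RK$. Now apply Lemma~\ref{L:Matlis}.
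\end{proof}

\begin{prop}\label{P:SFneg}
Over the local domain $R$ of Proposition~\ref{P:R}, there is a strongly flat module $F$ of countable rank whose completion is not isomorphic to the completion of a free module. There is no exact sequence $0\to R^{(\beta)}\to F\to Q^{(\gamma)}\to0$.
\end{prop}

\begin{proof}
Write $K^{(\N)}=A\oplus A'$ with $A$ as in Theorem~\ref{T:example}. Let $F$ and $F'$ be the preimages in $Q^{(\N)}$ of $A'$ and $A$, respectively. Their intersection is $R^{(\N)}$ and their sum is $Q^{(\N)}$, so there is an exact sequence
\[
0\la R^{(\N)}\la F\oplus F'\la Q^{(\N)}\la0.
\]
Hence $F$ is strongly flat. The module $F\otimes_RK\cong Q^{(\N)}/F\cong A$ is not a direct sum of copies of $K$. The first assertion follows by Lemma~\ref{L:Matlis}, and the second by tensoring with $K$.
\end{proof}

We can now put the two halves of the paper together.

\begin{thm}\label{T:main}
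For an infinite cardinal $\kappa$, consider the following statements.
\begin{enumerate}
\item $\MA_\kappa$ holds.
\item Over every ring, all direct summands of direct sums of $\kappa$-generated LE-modules are LE-decomposable.
\item Over every commutative local domain of cardinality at most $\kappa$, the completion of each strongly flat module is isomorphic to the completion of a free module.
\item Over every ring, all direct summands of countable direct sums of $\kappa$-generated LE-modules are LE-decomposable.
\item $\kappa<\dd$.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)\Leftrightarrow(5)$. Under Martin's axiom, all five statements are equivalent to $\kappa<2^{\aleph_0}$.
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2) is Theorem~\ref{T:MA}.

(2) $\Rightarrow$ (3) The proof of Proposition~\ref{P:SFpos} uses $\MA_\kappa$ only through (2).

(3) $\Rightarrow$ (5) follows from Proposition~\ref{P:SFneg}.

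(4) $\Rightarrow$ (5) follows from Theorem~\ref{T:example}, as $Q/R$ is $\dd$-generated.

(5) $\Rightarrow$ (4) is Theorem~\ref{T:d}.

Finally, (5) implies $\kappa<2^{\aleph_0}$, which implies (1) under Martin's axiom.
\end{proof}

\begin{cor}\label{C:indep}
If ZFC is consistent, then for $\kappa=\aleph_1$ each of the statements \textup{(2)}, \textup{(3)} and \textup{(4)} of Theorem~\ref{T:main} is independent of ZFC.
\end{cor}

\begin{proof}
They hold under $\MA_{\aleph_1}$. They fail under the continuum hypothesis, which gives $\dd=\aleph_1$. Both hypotheses are consistent with ZFC; see~\cite{Je}.
\end{proof}

\begin{rem}
Two questions are not settled here. Without Martin's axiom, we only know that the least $\kappa$ for which statement (2) fails lies between the least $\kappa$ for which $\MA_\kappa$ fails and $\dd$. Also, Proposition~\ref{P:SFpos} describes the completions of strongly flat modules. We do not know whether, for a local domain satisfying its hypotheses, the modules themselves occur in sequences~(SF).
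\end{rem}

\end{document}
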